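\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Mixed spectra with prescribed eigenvalues and multiplicity]
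{Mixed spectra of structures with finite local complexity:\\[2mm]
prescribed eigenvalues and Lebesgue multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Halmos--von Neumann theorem tells us which pure point spectra occur
for ergodic systems. We prove a counterpart for actions of $\ZZ^d$ and
$\RR^d$ in which a dense point spectrum coexists with an absolutely
continuous part. For every countable dense subgroup $\Gamma$ of the dual
group and every $m\in\NN\cup\{\infty\}$, there is an ergodic action whose
spectrum consists of the eigenvalues $\Gamma$ and a Lebesgue component of
multiplicity exactly $m$.

Apart from the pure point case, these are the only spectra with dense
eigenvalues and no singular continuous part. Each of them is realised by a
strictly ergodic subshift or, for $\RR^d$, by a Delone set of finite local
complexity.
\end{abstract}

\maketitle

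\section{Introduction}

A measure-preserving group action induces a unitary representation, and it
is a basic problem to decide which representations arise in this way. For
pure point spectrum, Halmos and von Neumann \cite{HvN} gave the answer: the
eigenvalues of an ergodic action are simple and form a countable group, and
every such group occurs. Beyond this case, the problem is largely open; see
\cite{Dan,KL} for surveys. It is also a problem of diffraction theory. For
structures of finite local complexity (FLC), Baake, Lenz and van Enter
\cite{BLvE} showed that the diffraction measures of the locally derived
factors together form a complete spectral invariant. The possible dynamical
spectra thus govern which combinations of Bragg peaks and diffuse
scattering a structure and its factors can display.

A natural mixed case is that of a dense group $\Gamma$ of eigenvalues with
an absolutely continuous background. An argument that goes back to Helson
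\cite{Hel} forces this background to be Lebesgue, with a constant
multiplicity $m$. In the absence of singular continuous spectrum, the pair
$(\Gamma,m)$ is therefore the only spectral invariant. The values $m=0$ and
$m=\infty$ are realised by a group rotation and by its product with a
Bernoulli shift. Products do not help for finite $m$, because each
eigenvalue contributes its own copy of the Lebesgue component.

Finite multiplicities have been found in special situations. Following work
of Helson and Parry \cite{HP}, Mathew and Nadkarni \cite{MN} obtained $m=2$
over an odometer, and the Rudin--Shapiro chain has the same multiplicity
\cite{Que}. Lebesgue components of any even multiplicity were constructed by
Ageev \cite{Ag} and Lema\'nczyk \cite{Lem}; see \cite{Frank} for lattice
substitutions. Guenais \cite{Gue} tied the existence of Morse sequences
with a simple Lebesgue component to that of flat polynomials with
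coefficients $\pm1$, and such polynomials have recently been announced
\cite{OAI2}. This concerns two-point extensions of suitable odometers. Also
recently, Banach's problem was solved by a transformation with simple
Lebesgue spectrum and no non-trivial eigenvalue \cite{OAI1}. None of these
results allows one to prescribe $\Gamma$. We know of no earlier example
with $0<m<\infty$ even for the eigenvalue group of the Fibonacci chain.

Below, we show that \emph{every pair $(\Gamma,m)$ occurs}, for $\ZZ^d$ and
for $\RR^d$, and that it occurs for a strictly ergodic FLC structure
(Theorem~\ref{thm:main}). This settles the realisation problem for spectra
with dense eigenvalues and no singular continuous part
(Corollary~\ref{coro:class}). For a single transformation, density just
means that there are infinitely many eigenvalues. For instance, every
aperiodic ergodic rotation has an extension of rank one that adds precisely
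one copy of Lebesgue spectrum.

We use cutting and stacking, where absolute continuity is governed by the
flatness of the polynomials that record the positions of one tower in the
next; compare \cite{Orn,Bou}. To produce the eigenvalues, these positions
must lie in ever smaller Bohr sets. An arithmetic progression stays in such
a set only for a limited time, so flat polynomials alone do not suffice. We
construct a whole \emph{dictionary} of them, whose dependence on a parameter
is, at most frequencies, close to a single character. Entries of the
dictionary can then be placed along arbitrarily long sets of return times of
the rotation without losing flatness. The average entry is measurable with
respect to the rotation, and it accounts for all of the singular spectrum.

Flatness from quadratic phases is classical \cite{Lit}, and stationary phase
is also used to move spectral mass in \cite{OAI1}. The idea of adjusting
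Fourier coefficients by quadratic phases and then packing frequency
intervals by a hypergraph matching, which we use in
Proposition~\ref{prop:pack}, goes back, as far as we know, to the work on
flat polynomials in \cite{OAI2}. We use no result of \cite{OAI1,OAI2}.

After some background in Section~\ref{sec:prelim}, we build the dictionary
in Section~\ref{sec:dict} and analyse return times in
Section~\ref{sec:return}. The two are combined for $\ZZ^d$ in
Section~\ref{sec:lattice}. Section~\ref{sec:flc} passes to subshifts and
Delone sets.

\section{Terminology and background}\label{sec:prelim}

We write $\e(x)=\exp(2\pi\mathrm{i}x)$, $\TT=\RR/\ZZ$ and
$[L]=\{0,\dots,L-1\}$, and identify $\TT$ with $[0,1)$ when convenient.
Compact groups carry normalised Haar measure. The measure of a set $S$, or
its cardinality if it is a finite set of indices, is denoted by $|S|$. For
a finitely supported function $g$ on $\ZZ^d$, we put
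$\widehat g(\theta)=\sum_t g(t)\,\e(\theta\cdot t)$.

Let $G=\ZZ^d$ or $\RR^d$, with dual group $\TT^d$ or $\RR^d$, act on a
standard probability space $(\XX,\mu)$ by measure-preserving maps $T_t$.
With $U_tf=f\circ T_{-t}$, the spectral measure of $f\in L^2(\XX,\mu)$ is
defined by
$\langle f|U_tf\rangle=\int\e(\theta\cdot t)\dd\sigma_f(\theta)$. Let
$\Gamma$ be a countable subgroup of $\widehat G$. We say that the spectrum
is of \emph{type $(\Gamma,m)$} if $U$ is the direct sum of the characters in
$\Gamma$, each taken once, and of $m$ copies of the regular representation
on $L^2(G)$. Such an action is ergodic.

\begin{lemma}\label{lem:helson}
If an ergodic action has a dense group of eigenvalues, the absolutely
continuous part of\/ $U$ is a multiple of the regular representation.
\end{lemma}

\begin{proof}
Multiplication by an eigenfunction of modulus one is unitary and translates
all spectral measures by the eigenvalue. The multiplicity function of the
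absolutely continuous part is thus invariant, almost everywhere, under a
dense group of translations. Hence it is almost everywhere constant.
\end{proof}

Our systems come from the $(C,F)$-form of cutting and stacking
\cite{Dan2}. Fix $m\in\NN$ and write $\ZZ_m=\ZZ/m\ZZ$. The data are cubes
$F_n=[h_n]^d$ with $h_n\to\infty$, finite sets $C_n\subset\ZZ^d$, and labels
$\zeta_n\colon C_n\to\ZZ_m$. We require that the sets $F_{n-1}+c$ with
$c\in C_n$ are disjoint subsets of $F_n$, and that
\begin{equation}\label{eq:fill}
  |F_{n-1}|\,|C_n| \;\ge\; (1-2^{-n})\,|F_n| \qquad (n\ge1).
\end{equation}
Put $\XX_n=F_n\times\ZZ_m\times C_{n+1}\times C_{n+2}\times\cdots$, and
embed $\XX_{n-1}$ into $\XX_n$ by
\[
  (t,a,c_n,c_{n+1},\dots)\,\longmapsto\,
  (t+c_n,\,a+\zeta_n(c_n),\,c_{n+1},\dots).
\]
By \eqref{eq:fill}, the union $\XX$ of the $\XX_n$ carries a probability
measure $\mu$ whose restriction to each $\XX_n$ is a multiple of the
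product of the uniform distributions. The group $\ZZ^d$ acts by translating
the first coordinate in $\XX_n$, for $n$ large enough. This is defined
almost everywhere and preserves $\mu$. For $m=1$, the action is of
\emph{rank one}.

Translation of the second coordinate commutes with the action, so
$L^2(\XX,\mu)=\bigoplus_\chi\cH_\chi$, where $\chi$ runs through the
characters of $\ZZ_m$. For $g\in\ell^2(F_n)$, let $[g]_n\in\cH_\chi$ be the
function that equals
$(|F_n|/\mu(\XX_n))^{1/2}\,g(t)\,\overline{\chi(a)}$ on $\XX_n$ and
vanishes elsewhere. The map $g\mapsto[g]_n$ is an isometry, and
\begin{equation}\label{eq:rho}
  [g]_{n-1}=[g*\rho_n]_n \quad\text{for } g\in\ell^2(F_{n-1}),
  \qquad\text{where}\quad
  \rho_n=|C_n|^{-1/2}\sum_{c\in C_n}\chi(\zeta_n(c))\,\delta_c .
\end{equation}
The ranges of these isometries increase, and their union is dense in
$\cH_\chi$. We put $P_n=\widehat{\rho_n}$ and suppress the dependence on
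$\chi$.

\begin{lemma}\label{lem:riesz}
Each\/ $\cH_\chi$ has simple spectrum. The spectral measure of\/ $[g]_n$ is
the weak limit of\/ $|\widehat g\,P_{n+1}\cdots P_N|^2\dd\theta$ as\/
$N\to\infty$.
\end{lemma}

\begin{proof}
We have $[\delta_t]_n=U_t[\delta_0]_n$ for $t\in F_n$. So $\cH_\chi$ is the
closure of an increasing union of cyclic subspaces, which gives the first
claim. Next, $[g]_n=[g_N]_N$ with $g_N=g*\rho_{n+1}*\dots*\rho_N$. The
difference between $\langle[g]_n|U_s[g]_n\rangle$ and
$\langle g_N|\delta_s*g_N\rangle$ comes from points whose first coordinate
in $\XX_N$ is within distance $|s|$ of the boundary of $F_N$. Their measure
tends to $0$, and $[g]_n$ is bounded. This gives the second claim.
\end{proof}

We need two standard facts on quadratic phases.

\begin{lemma}\label{lem:chirp}
\textup{(1)} Let\/ $c_k$ be the Fourier coefficients of\/
$x\mapsto\e(\frac12ax^2+bx)$ on\/ $[0,1)$, and let\/ $I$ be the interval
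between\/ $b$ and\/ $b+a$. Then\/
$\sum_k\bigl(|c_k|-|a|^{-1/2}1_I(k)\bigr)^2\to0$ as\/ $|a|\to\infty$,
uniformly in\/ $b$.

\textup{(2)} Let\/ $0<|\varrho|<\frac12$, and let\/ $I$ be the interval
between\/ $0$ and\/ $\varrho$. As\/ $L\to\infty$, the modulus of\/
$L^{-1/2}\sum_{j\in[L]}\e\bigl(j\tau-\varrho j^2/(2L)\bigr)$ converges to\/
$|\varrho|^{-1/2}1_I(\tau)$ in\/ $L^2(\TT)$.
\end{lemma}

\begin{proof}
Completing the square, and using that the Fresnel integral
$\int_\RR\e(y^2/2)\dd y$ has modulus $1$, we find
$\bigl|\int_0^1\e(\frac12ax^2-ax_0x)\dd x\bigr|=(1+o(1))\,|a|^{-1/2}$,
uniformly for $x_0$ in a compact subset of $(0,1)$. For $\tau\in I$, the sum
in (2) differs from the corresponding integral by $O(1)$, because the
derivative of the phase is monotone and of modulus at most $\frac12$; see
\cite[Ch.~V, Lemma~4.4]{Zyg}. In both cases, we thus have the claimed
asymptotics on $I$, apart from arbitrarily small portions at its ends. By
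Parseval's identity, the remaining mass is arbitrarily small.
\end{proof}

Finally, we use the following case of Pippenger's theorem. Fix $r\ge2$, and
consider a sequence of $r$-uniform hypergraphs in which two vertices lie in
at most one common edge. Suppose that, for some $\Delta\to\infty$, all
degrees are $O(\Delta)$, and all but a vanishing proportion of the vertices
have degree $(1+o(1))\Delta$. Then there are matchings that cover all but a
vanishing proportion of the vertices. This is \cite[Thm.~4.7.1]{AS}, where
it is stated for covers. To obtain matchings, one first discards the
isolated vertices, and in the end those edges of the cover that meet another
one.

\section{Dictionaries of flat polynomials}\label{sec:dict}

If $\KK$ is a torus and $\cK$ a finite set of non-zero integer vectors, we
write
\[
  \cU(\cK)=\{\xi\mapsto u\,\e(\kappa\cdot\xi) \mid
  |u|=1,\ \kappa\in\cK\}\;\subset\;L^2(\KK).
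\]
Our first result produces sequences in $\TT^2$ along which different
characters have flat Fourier transforms, with supports that are disjoint
according to a prescribed pattern.

\begin{prop}\label{prop:pack}
Let\/ $K\subset\ZZ^2$ be finite with\/ $K\cap(-K)=\varnothing$, let\/
$S_k\subset[0,1)^2$ be Borel sets of positive measure for\/ $k\in K$, and
let\/ $\eps>0$. There are\/ $M\in\NN$, a torus\/ $\KK$, measure-preserving
maps\/ $x_i\colon\KK\to\TT^2$ for\/ $i\in[M]$, a finite set\/ $\cK$ of
non-zero frequencies, and Borel sets\/ $E_k\subset\TT$ with the following
properties.
\begin{enumerate}
\item If\/ $S_k\cap S_{k'}=\varnothing$, then\/
  $E_k\cap E_{k'}=\varnothing$.
\item For each\/ $k\in K$, there is a measurable\/ $Y_k$ with\/
  $Y_k(\cdot,\tau)\in\cU(\cK)$ for all\/ $\tau$ and
\[
  \Bigl\|M^{-1/2}\sum_{i\in[M]}\e\bigl(k\cdot x_i(\xi)+i\tau\bigr)
  -|S_k|^{-1/2}\,1_{E_k}(\tau)\,Y_k(\xi,\tau)\Bigr\|_{L^2(\KK\times\TT)}
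  <\eps .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta>0$ be small. We obtain (2) with an error $O(\delta)$.

\smallskip\noindent\emph{Step 1: Non-parallel frequencies.}
Choose $\beta\in\RR^2$ with $k\cdot\beta\notin\ZZ$ for all $k\in K$, and
define the measure-preserving map
$\Psi_1(x,y)=x+(y_1+\dots+y_N)\beta$ from $\TT^2\times[0,1)^N$ to $\TT^2$.
The function $y\mapsto\e(y\,k\cdot\beta)$ on $[0,1)$ has a non-zero Fourier
coefficient $b_k$ at $1$. The frequencies of $\e(k\cdot\Psi_1)$ have the form
$(k,l)$ with $l\in\ZZ^N$, and those for which no coordinate of $l$ equals
$1$ carry the squared norm $(1-|b_k|^2)^N$. For large $N$, the function
$\e(k\cdot\Psi_1)$ is thus within $\delta$ in $L^2$ of a trigonometric
polynomial with coefficients $a_\nu\ne0$, $\nu\in\cN_k$, where all
$\nu\in\cN_k$ are primitive vectors that begin with $k$. Parallel primitive
vectors agree up to sign. Since $K\cap(-K)=\varnothing$, the elements of
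$\cN=\bigcup_k\cN_k$ are pairwise non-parallel.

\smallskip\noindent\emph{Step 2: Adjusting the coefficients.}
Choose an integer vector $v$ with $\nu\cdot v\ne0$ for all $\nu\in\cN$, and
put $t_\nu=|a_\nu|^2|S_k|/|\nu\cdot v|$ for $\nu\in\cN_k$. For each $\nu$,
choose a real vector $w_\nu$ that is orthogonal to $\nu$ and to no other
element of $\cN$. For small $\varrho>0$, put
\[
  A_\nu=w_\nu+\frac{\varrho\,t_\nu}
  {|\nu|^2\prod_{\nu'\ne\nu}|\nu\cdot w_{\nu'}|}\,\nu ,
  \qquad\text{so that}\qquad
  \prod_{\nu'\in\cN}|\nu\cdot A_{\nu'}|=\varrho\,t_\nu\,(1+O(\varrho)).
\]
On $\KK=\TT^{2+N}\times[0,1)^{\cN}$, consider the measure-preserving map
\[
  \Psi(y,u)=\Psi_1\Bigl(y+\tfrac12\Lambda\sum_{\nu\in\cN}
  u_\nu^2A_\nu\Bigr).
\]
Under this substitution, $\e(\nu\cdot y)$ is multiplied by a product of
quadratic phases in the variables $u_{\nu'}$. By Lemma~\ref{lem:chirp}(1),
for large $\Lambda$, the moduli of the Fourier coefficients of this product
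are close in $\ell^2$ to the constant
$\bigl(\Lambda^{|\cN|}\prod_{\nu'}|\nu\cdot A_{\nu'}|\bigr)^{-1/2}$ on a
box, and to $0$ elsewhere. Let $\cK_k$ consist of the vectors
$\kappa=(\nu,l)$ with $\nu\in\cN_k$ and $l$ in that box, and put
$n_\kappa=\nu\cdot v$. After padding $v$ with zeros, we have
$n_\kappa=\kappa\cdot v$. Taking $\varrho$ small and then $\Lambda$ large,
and setting $\lambda=\varrho^{-1}\Lambda^{-|\cN|}$, we get
\begin{equation}\label{eq:coeff}
  \Bigl\|\e(k\cdot\Psi(\xi))-\sum_{\kappa\in\cK_k}c_\kappa\,
  \e(\kappa\cdot\xi)\Bigr\|_2=O(\delta)
  \qquad\text{with}\quad
  |c_\kappa|^2=\frac{\lambda\,|n_\kappa|}{|S_k|}.
\end{equation}
The elements of $\cK=\bigcup_k\cK_k$ are pairwise non-parallel, and we may
assume $r:=|\cK|\ge2$. After multiplying $\lambda$ by a factor
$1-O(\delta)$, we also have $\sum_{\kappa\in\cK_k}|c_\kappa|^2\le1$ for each
$k$. We can therefore choose disjoint Borel sets $S_\kappa\subset S_k$, for
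$\kappa\in\cK_k$, with $|S_\kappa|=\lambda|n_\kappa|$.

\smallskip\noindent\emph{Step 3: Packing.}
Choose integer vectors $v',v''$ such that the pairs
$(\kappa\cdot v',\kappa\cdot v'')$ are pairwise linearly independent. For a
large prime $q$, the linear forms
$\kappa(\omega)=\kappa\cdot(\omega_1v'+\omega_2v'')$ on $\FF_q^2$ are then
pairwise independent. Fix a large integer $\ell$, and cut $[0,q)$ into
consecutive \emph{cells} of length $\ell$, the last one possibly shorter.
Give each cell a uniformly random colour in $[0,1)^2$ and, for each
$\kappa$, a uniformly random residue modulo $|n_\kappa|$, all independently.
Let $V_\kappa$ be the set of $a\in[q]=\FF_q$ whose cell has its colour in
$S_\kappa$ and which lie in the residue class chosen for $\kappa$ in that
cell. Each event $a\in V_\kappa$ has probability $\lambda$, and events that
concern different cells are independent.

Consider the $r$-uniform hypergraph on the disjoint union of the $V_\kappa$
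that has an edge $(\kappa(\omega))_{\kappa\in\cK}$ for each $\omega$ with
$\kappa(\omega)\in V_\kappa$ for all $\kappa$. Two vertices lie in at most
one common edge, and all degrees are at most $q$. Put
$\Delta=\lambda^{r-1}q$, and let $q\to\infty$ with all other data fixed. For
$a\in\FF_q$, let $d(\kappa,a)$ count the points $\omega$ on the line
$\kappa(\omega)=a$ with $\kappa'(\omega)\in V_{\kappa'}$ for all
$\kappa'\ne\kappa$. If $a\in V_\kappa$, this is the degree of that vertex.

There are only $O(q)$ points $\omega$ for which two of the values
$\kappa'(\omega)$ lie in the same cell. So all but $O(\sqrt q)$ of our lines
contain at most $\sqrt q$ such points, and for these lines $d(\kappa,a)$ has
mean $\Delta+O(\sqrt q)$. It is a sum of $q$ indicator variables, each
independent of all but $O(1)$ others, because every form $\kappa'\ne\kappa$
is injective on the line. Its variance is thus $O(q)$. Likewise,
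$|V_\kappa|$ has mean $\lambda q$ and variance $O(q)$. By Chebyshev's
inequality, there is an outcome with $|V_\kappa|=(1+o(1))\lambda q$ for all
$\kappa$, in which all but $o(q)$ vertices have degree $(1+o(1))\Delta$.

Pippenger's theorem gives a matching with $(1-o(1))\lambda q$ edges. Discard
the edges that have a vertex within distance $\max_\kappa|n_\kappa|$ of the
end of a cell. There are at most $\delta\lambda q/2$ of them if $\ell$ was
chosen large enough. So we can keep $B=\lfloor(1-\delta)\lambda q\rfloor$
edges. Denote the corresponding integer vectors $\omega_1v'+\omega_2v''$ by
$\omega^{(b)}$, with $b\in[B]$, and let $I_{b,\kappa}\subset\TT$ be the open
arc from $\kappa\cdot\omega^{(b)}/q$ to
$(\kappa\cdot\omega^{(b)}+n_\kappa)/q$. For fixed $\kappa$, these arcs are
disjoint, and each lies in a rescaled cell with colour in $S_\kappa$. Put
$E_\kappa=\bigcup_bI_{b,\kappa}$ and
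$E_k=\bigcup_{\kappa\in\cK_k}E_\kappa$. The latter union is disjoint, and
(1) holds.

\smallskip\noindent\emph{Step 4: Sampling.}
Let $M=BL$. For $i=bL+j$ with $b\in[B]$ and $j\in[L]$, put
\[
  y_i=-\frac{j\,\omega^{(b)}}{q}-\frac{j^2\,v}{2qL}
  \qquad\text{and}\qquad x_i(\xi)=\Psi(\xi+y_i).
\]
By Parseval's identity in $\tau$ and \eqref{eq:coeff}, the normalised sum in
(2) is within $O(\delta)$ of
\[
  \sum_{\kappa\in\cK_k}c_\kappa\,\e(\kappa\cdot\xi)\,g_\kappa(\tau),
  \qquad\text{where}\quad
  g_\kappa(\tau)=M^{-1/2}\sum_{i\in[M]}\e(\kappa\cdot y_i+i\tau).
\]
Apply Lemma~\ref{lem:chirp}(2) to each of the $B$ blocks of this sum. Since
the arcs $I_{b,\kappa}$ are disjoint, $|g_\kappa|$ converges in $L^2(\TT)$
to $(q/(B|n_\kappa|))^{1/2}\,1_{E_\kappa}$ as $L\to\infty$. Hence
$|c_\kappa g_\kappa|$ converges to
$(\lambda q/B)^{1/2}|S_k|^{-1/2}\,1_{E_\kappa}$. As
$\lambda q/B=1+O(\delta)$, this proves (2).
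\end{proof}

We now apply this to displacements of points. One should think of the $i$-th
point of an arithmetic progression as being moved by $j_i(\xi)$ steps of a
much smaller size, and as carrying the label $z_i(\xi)$.

\begin{prop}\label{prop:dict}
Let\/ $m\in\NN$ and\/ $\eps>0$. There are\/ $M,p\in\NN$, a torus\/ $\KK$, a
finite set\/ $\cK$ of non-zero frequencies, and Borel maps\/
$j_i\colon\KK\to[p]$ and\/ $z_i\colon\KK\to\ZZ_m$ for\/ $i\in[M]$, such
that\/ $z_i$ is uniformly distributed and independent of\/ $j_i$, and such
that, for every character\/ $\chi$ of\/ $\ZZ_m$, the functions
\[
  Q^\chi_{\varphi,\tau}(\xi)=M^{-1/2}\sum_{i\in[M]}\chi(z_i(\xi))\,
  \e\bigl(\varphi\,j_i(\xi)+i\tau\bigr)
  \quad\text{satisfy}\quad
  \int_{\TT^2}\dist\bigl(Q^\chi_{\varphi,\tau},\cU(\cK)\bigr)^2
  \dd\varphi\dd\tau<\eps^2 .
\]
\end{prop}

\begin{proof}
Let $\delta>0$ be small. Given sets $S_k$, call a trigonometric polynomial
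\emph{adapted} if its non-zero coefficients satisfy $|c_k|^2=|S_k|$ and the
corresponding sets $S_k$ are pairwise disjoint. We first construct a bounded
function $j\colon[0,1)\to\NN_0$ and one family of sets for which
$x\mapsto\e(\varphi j(x))$ is close to an adapted polynomial, for most
$\varphi\in(0,\frac12)$.

Let $\beta_l(\varphi)$ be the Fourier coefficients of the function
$s\mapsto\e(-\varphi s)$ on $[0,1)$. They are continuous and non-zero for
$0<\varphi\le\frac12$, their squared moduli sum to $1$, and
$|\beta_l(\varphi)|\le1/(\pi|\varphi+l|)$. Moreover,
\[
  \e(\varphi\lfloor s\rfloor)=\sum_{l\in\ZZ}\beta_l(\varphi)\,
  \e\bigl((\varphi+l)s\bigr)
\]
in the local $L^2$ sense. For parameters $a,\Lambda\ge1$, put
$s(x)=a(\Lambda x+\frac12x^2)$ and $j(x)=\lfloor s(x)\rfloor$. The
distribution of $s(x)$ modulo $1$ has density at most $3$. So we can fix
$l_0$, independently of $a$, $\Lambda$ and $\varphi$, such that truncation
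to $|l|\le l_0$ changes $\e(\varphi j(x))$ by less than $\delta$ in
$L^2(\dd x)$. By Lemma~\ref{lem:chirp}(1), as $a\to\infty$ and uniformly for
$\varphi\in[\delta,\frac12]$, the moduli of the Fourier coefficients of
$\e((\varphi+l)s(x))$ are close in $\ell^2$ to $(a|\varphi+l|)^{-1/2}$ on the
integers between $a\Lambda(\varphi+l)$ and $a(\Lambda+1)(\varphi+l)$, and to
$0$ elsewhere.

Cut $(\delta,\frac12)$ into short open intervals $I$, and pick
$\varphi_I\in I$. For each $I$, choose disjoint subintervals of $[0,1)$ of
lengths $|\beta_l(\varphi_I)|^2$, for $|l|\le l_0$. Divide the $l$-th of
them into $N_{I,l}=\lfloor a|\varphi_I+l|\rfloor$ equal pieces, indexed by
the residues modulo $N_{I,l}$. For an integer $k\in a\Lambda(I+l)$, let
$S'_k$ be the piece with index $k$. The ranges $a\Lambda(I+l)$ are mutually
disjoint, and their union does not meet its negative.

Suppose that $\varphi\in I$ has distance more than $2(l_0+1)/\Lambda$ from
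the ends of $I$. Take the $N_{I,l}$ consecutive integers that start at
$a\Lambda(\varphi+l)$ and lead away from $0$. They lie in $a\Lambda(I+l)$.
The sets $S'_k$ that belong to these integers, for all $|l|\le l_0$ together,
are pairwise disjoint, and $|S'_k|=|\beta_l(\varphi_I)|^2/N_{I,l}$. Now
choose the intervals $I$ short enough, then $\Lambda$ large, and then $a$
large. For all $\varphi\in(0,\frac12)$ outside a set of measure $2\delta$,
the function $\e(\varphi j(x))$ is then within $2\delta$ of an adapted
polynomial.

The functions $y\mapsto\chi(\lfloor my\rfloor)$ have their frequencies in
different residue classes modulo $m$ for different $\chi$. Truncate each of
their Fourier series with an error below $\delta$. For each $\chi$, choose
disjoint intervals $S''_{k'}\subset[0,1)$ whose lengths are the squared
moduli of the remaining non-zero coefficients. Let $K$ be the set of all
pairs $(k,k')$ obtained, and put $S_{(k,k')}=S'_k\times S''_{k'}$. Then
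$K\cap(-K)=\varnothing$. For every $\chi$ and every non-exceptional
$\varphi$, the function $\e(\varphi j(x))\chi(\lfloor my\rfloor)$ on $\TT^2$
is within $O(\delta)$ of an adapted polynomial
$\sum_{k\in K}c_k\,\e(k\cdot(x,y))$.

Apply Proposition~\ref{prop:pack} with accuracy $\delta/|K|$. Let $j_i(\xi)$
and $z_i(\xi)$ be the values of $j(x)$ and $\lfloor my\rfloor$ at
$(x,y)=x_i(\xi)$. They have the required distribution. By Parseval's
identity in $\tau$, for non-exceptional $\varphi$, the function
$Q^\chi_{\varphi,\tau}(\xi)$ has norm $1$ in $L^2(\KK\times\TT)$ and is
within $O(\delta)$ of
\[
  Y(\xi,\tau)=\sum_{k:\,c_k\ne0}\frac{c_k}{|c_k|}\,1_{E_k}(\tau)\,
  Y_k(\xi,\tau).
\]
The sets $E_k$ in this sum are disjoint, so $Y(\cdot,\tau)$ is either $0$ or
an element of $\cU(\cK)$. Since $\|Y\|_2=1-O(\delta)$, the first case occurs
on a set of measure $O(\delta)$. Hence
$\int\dist(Q^\chi_{\varphi,\tau},\cU(\cK))^2\dd\tau=O(\delta)$. For
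exceptional $\varphi$, this integral is at most $4$. The range
$-\frac12<\varphi<0$ follows by complex conjugation, once $\cK$ is replaced
by $\cK\cup(-\cK)$.
\end{proof}

\section{Return times of group rotations}\label{sec:return}

Let $\Gamma$ be a countable dense subgroup of $\TT^d$, and let $\YY$ be the
compact dual of the discrete group $\Gamma$. The canonical homomorphism
$\iota\colon\ZZ^d\to\YY$ has dense image, and it is injective because
$\Gamma$ is dense. Translation by $\iota(t)$ thus defines a free and uniquely
ergodic action, with spectrum of type $(\Gamma,0)$. We fix an invariant
metric on $\YY$ and write $\|y\|$ for the distance from $y$ to $0$.

\begin{lemma}\label{lem:rokhlin}
Let\/ $\eta,\delta>0$. For all large\/ $L$, there is an open set\/
$W\subset\{y \mid \|y\|<\eta\}$ with\/ $|W|>(1-\delta)L^{-d}$ such that the
sets\/ $\overline W+\iota(s)$, $s\in[L]^d$, are pairwise disjoint.
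\end{lemma}

\begin{proof}
By minimality, there are $\ell\in\NN$ and a Borel map
$b\colon\YY\to[\ell]^d$ with $\|y+\iota(b(y))\|<\eta$ for all $y$. Rokhlin's
lemma for free $\ZZ^d$-actions \cite{Con} gives a Borel set $W'$ with
$|W'|>(1-\delta/2)(L+\ell)^{-d}$ whose translates by $\iota([L+\ell]^d)$ are
disjoint. The set $\{y+\iota(b(y))\mid y\in W'\}$ has the same measure, and
its translates by $\iota([L]^d)$ are disjoint. Choose a compact subset of
nearly the same measure, and let $W$ be a small neighbourhood of it.
\end{proof}

Call $D\subset\ZZ^d$ a \emph{$(J,r,M_0)$-set} if it is a disjoint union of
at most $J$ translates of one progression
$\{x_1g_1+\dots+x_rg_r\mid x_l\in[M_l]\}$, in which all these sums are
distinct and all $M_l\ge M_0$. The point of the next lemma is that $J$ and
$r$ stay fixed while the window grows.

\begin{lemma}\label{lem:gap}
Let\/ $W\subset\YY$ be open and\/ $0<\delta<|W|$. There are\/ $J,r\in\NN$
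such that, for each\/ $M_0$ and all sufficiently large\/ $H$, the set\/
$\{t\in[H]^d\mid\iota(t)\in W\}$ contains a\/ $(J,r,M_0)$-set with at
least\/ $(|W|-\delta)H^d$ elements.
\end{lemma}

\begin{proof}
The group $\YY$ is the inverse limit of the duals of the finitely generated
subgroups of $\Gamma$. After shrinking $W$ slightly, we may thus assume that
$\YY=\TT^s\times A$ with $A$ finite. We shall only use that $\iota$ has
dense image. Put $\Lambda=\iota^{-1}(\TT^s\times\{0\})$, which has index
$|A|$ in $\ZZ^d$, and $r=d+s$. Then
\[
  \Lambda_H=\{(t/H,y)\in\RR^d\times\RR^s \mid
  t\in\Lambda,\ y\equiv\iota(t)\bmod\ZZ^s\}
\]
is a lattice of covolume $|A|H^{-d}$. Since $\iota(\Lambda)$ is dense in
$\TT^s$, the covering radius of $\Lambda_H$ tends to $0$ as $H\to\infty$.

Choose a basis $b_1,\dots,b_r$ of $\Lambda_H$ with
$\prod_l|b_l|\le c\cdot\mathrm{covol}(\Lambda_H)$, where $c$ depends only on
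$r$; see \cite[Prop.~1.6]{LLL}. The distance from $b_l$ to the span of the
other basis vectors is at least $|b_l|/c$. The lattice lies on parallel
hyperplanes with this spacing, so $|b_l|\to0$ for each $l$. Fix a small
$\varrho>0$ and put $M_l=\lfloor\varrho/|b_l|\rfloor$, which tends to
infinity. The half-open parallelepiped $\Pi$ spanned by the vectors $M_lb_l$
has diameter at most $r\varrho$ and, for large $H$, volume at least
$(\varrho/2)^r/c$.

For each coset $t_0+\Lambda$, let $O$ be the open set of all
$(x,y)\in(0,1)^d\times(0,1)^s$ with $\iota(t_0)+(y,0)\in W$. The average of
the volumes of these $|A|$ sets is $|W|$. The points of
$(t_0/H,0)+\Lambda_H$ in $O$ are mapped injectively, by $(x,y)\mapsto Hx$, to
return times in $[H]^d\cap(t_0+\Lambda)$. Tile $\RR^r$ by translates of
$\Pi$ with vertices in $(t_0/H,0)+\Lambda_H$, and keep the tiles that lie in
$O$. There are at most $c\,(2/\varrho)^r$ of them. If $\varrho$ is small,
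they fill $O$ up to a volume less than $\delta$, for all $H$. Each tile
contains $\mathrm{vol}(\Pi)\,H^d/|A|$ points, which are mapped onto a
translate of one and the same progression. Summing over the cosets proves
the claim.
\end{proof}

Next, we need one sequence whose first $k_0$ powers are all flat, even after
the sequence has been cut into pieces that receive independent phases.

\begin{lemma}\label{lem:powers}
Let\/ $J,k_0\in\NN$ and\/ $\delta>0$. For all large\/ $M$, there are real
numbers\/ $y_{j,x}$ such that, for\/ $1\le|k|\le k_0$, the function
\[
  A_k(\alpha,\tau)=(JM)^{-1/2}\sum_{j\in[J]}\sum_{x\in[M]}
  \e(k\,y_{j,x}+\alpha_j+x\tau)
  \quad\text{satisfies}\quad
  \bigl\||A_k|-1\bigr\|_{L^2(\TT^J\times\TT)}<\delta .
\]
\end{lemma}

\begin{proof}
Let $N$ be the largest integer with $N\le JM$ and $N\equiv1\bmod k_0!$. With
$t=jM+x$, put $y_{j,x}=(N-1)t^2/(2N k_0!)$. By conjugation, we may assume
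$k>0$. Put $q=k_0!/k$ and $c=(N-1)/q$, so that $c\in\NN$ and
$qc\equiv-1\bmod N$. Replacing $\alpha_j$ by $\alpha_j+jM\tau$ preserves the
measure. Dropping the terms with $t\ge N$ and normalising by $\sqrt N$ costs
$o(1)$ in $L^2$. It thus suffices to consider
\[
  A(\tau)=N^{-1/2}\sum_{t\in[N]}\psi(t)\,
  \e\Bigl(\frac{ct^2}{2N}+t\tau\Bigr),
\]
where $|\psi|=1$ and $\psi$ is constant on each of $J$ consecutive
intervals. We have
\[
  \bigl\||A|^2-1\bigr\|_2^2=\frac2{N^2}\sum_{u=1}^{N-1}|r_u|^2
  \qquad\text{with}\quad
  r_u=\sum_{t\in[N-u]}\psi(t+u)\,\overline{\psi(t)}\,\e(wt/N),
\]
where $w$ is the residue of $cu$ modulo $N$ of least absolute value. The map
$u\mapsto w$ is a bijection onto the non-zero residues.

The sum $r_u$ splits into at most $2J$ geometric sums, so $|r_u|\le JN/|w|$.
On the other hand, $u\equiv-qw\bmod N$ implies $\min(u,N-u)\le q|w|$. If
$N-u\le q|w|$, then $|r_u|\le q|w|$. If $u\le q|w|$, we compare $r_u$ with
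$\sum_{t\in[N]}\e(wt/N)=0$. There are $u$ missing terms and at most $Ju$
terms with $\psi(t+u)\ne\psi(t)$, so $|r_u|\le3Jq|w|$. Altogether,
\[
  \bigl\||A|^2-1\bigr\|_2^2\le\frac{18J^2}{N^2}\sum_{w\ne0}
  \min\Bigl(\frac N{|w|},\,q|w|\Bigr)^2=O\bigl(J^2\sqrt{q/N}\,\bigr).
\]
This tends to $0$, and $\bigl||A|-1\bigr|\le\bigl||A|^2-1\bigr|$.
\end{proof}

\begin{prop}\label{prop:marks}
Let\/ $\cK$ be a finite set of non-zero frequencies of a torus\/ $\KK$, and
let\/ $J,r\in\NN$ and\/ $\delta>0$. There is an\/ $M_0$ such that every\/
$(J,r,M_0)$-set\/ $D$ carries uniformly distributed, pairwise independent
random variables\/ $\xi_t\in\KK$, $t\in D$, for which
\[
  G_\kappa(\theta)=|D|^{-1/2}\sum_{t\in D}\e(\kappa\cdot\xi_t+\theta\cdot t)
  \quad\text{satisfies}\quad
  \EE\bigl(|G_\kappa(\theta)|-1\bigr)^2\le\delta^2
\]
for all\/ $\theta\in\TT^d$ and all\/ $\kappa\in\cK$.
\end{prop}

\begin{proof}
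Choose an integer vector $v$ with $\kappa\cdot v\ne0$ for all
$\kappa\in\cK$, and put $k_0=\max_\kappa|\kappa\cdot v|$. Write the points of
$D$ as $t=t_j+\sum_lx_lg_l$ with $j\in[J']$, where $J'\le J$. Apply
Lemma~\ref{lem:powers} with accuracy $\delta/r$, for $J'$ pieces of length
$M_1$, and for one piece of length $M_l$ when $l\ge2$. Call the resulting
numbers $y^{(1)}_{j,x}$ and $y^{(l)}_x$, and put
\[
  \xi_t=\Bigl(y^{(1)}_{j,x_1}+\sum_{l\ge2}y^{(l)}_{x_l}\Bigr)v
  +\omega'_j+\sum_{l}x_l\,\omega_l ,
\]
with independent, uniformly distributed $\omega'_j,\omega_l\in\KK$. The
$\xi_t$ are uniformly distributed and pairwise independent. For fixed
$\theta$ and $\kappa$, the numbers
$\alpha_j=\kappa\cdot\omega'_j+\theta\cdot t_j$ and
$\tau_l=\kappa\cdot\omega_l+\theta\cdot g_l$ are independent and uniform in
$\TT$. So $|G_\kappa(\theta)|$ is a product of $r$ independent factors of the
form $|A_{\kappa\cdot v}|$. Each has $L^2$-norm $1$ and is within $\delta/r$
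of $1$. The claim follows by telescoping.
\end{proof}

\section{The case of lattice actions}\label{sec:lattice}

Fix $\Gamma$ as in Section~\ref{sec:return}, fix $m\in\NN$, and put
$\delta_n=2^{-n}$. Together with the towers, we construct bounds
$1=B_0\le B_1\le\cdots$ and radii $\eta_n>0$ with $\eta_1=1$ and
$\eta_{n+1}\le\eta_n/2$. We set
\begin{equation}\label{eq:eps}
  \eps_n=\delta_n^3/B_{n-1}^2 .
\end{equation}
The order of the choices matters. The dictionary for step $n+1$ is selected
before the size $h_n$ of the $n$-th tower, and $B_n$ does not depend on
$h_n$. Objects that are only used within one step carry no index $n$.

\smallskip\noindent\emph{Preparation of step $n$.}
This depends only on $\eps_n$ and $\eta_n$. Apply
Proposition~\ref{prop:dict} with $\eps=\eps_n/(9dm)$. Let
$\mathbf u_1,\dots,\mathbf u_d$ be the standard basis of $\ZZ^d$. By
compactness of $\YY$, the integers $S$ for which all
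$\|\iota(S\mathbf u_l)\|$ are below a given positive bound form a relatively
dense set. Choose $R\in\NN$ with $\|\iota(R\mathbf u_l)\|<\eta_n/(3dp)$ for
all $l$. The curve $\theta\mapsto(R\theta,S\theta)$ equidistributes in
$\TT^2$ as $S\to\infty$, and the integrand in Proposition~\ref{prop:dict} is
continuous. There is thus a threshold $h_n^*\ge n$ such that, for each
$h\ge h_n^*$, some integer $S$ satisfies
\begin{equation}\label{eq:S}
\begin{gathered}
  h+pR\le S\le\Bigl(1+\frac{\delta_n}{4d}\Bigr)h, \qquad
  \|\iota(S\mathbf u_l)\|<\frac{\eta_n}{3dM}\quad\text{for all } l,\\
  \int_\TT\dist\bigl(Q^\chi_{R\theta,S\theta},\cU(\cK)\bigr)^2\dd\theta
  <\eps^2\quad\text{for all }\chi ,
\end{gathered}
\end{equation}
and such that Lemma~\ref{lem:rokhlin} applies to $L=MS$, with
$\eta=\eta_n/3$ and $\delta=\delta_n/4$.

We begin by preparing step $1$ and choosing $h_0\ge h_1^*$. Now suppose that
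step $n$ is prepared and that $h_{n-1}\ge h_n^*$.

\smallskip\noindent\emph{The blocks.}
Take $S$ and $L$ as above, for $h=h_{n-1}$. For
$\xi=(\xi^1,\dots,\xi^d)\in\KK^d$ and $i\in[M]^d$, define a position and a
label by
\[
  c_i(\xi)=\sum_{l=1}^d\bigl(S\,i_l+R\,j_{i_l}(\xi^l)\bigr)\mathbf u_l
  \qquad\text{and}\qquad \zeta_i(\xi)=z_{i_1}(\xi^1).
\]
By \eqref{eq:S}, the cubes $F_{n-1}+c_i(\xi)$ are disjoint subsets of the
\emph{block} $[L]^d$. For each $\chi$, put
\[
  q_\xi=M^{-d/2}\sum_{i\in[M]^d}\chi(\zeta_i(\xi))\,\delta_{c_i(\xi)}
  \qquad\text{and}\qquad q_*=\int_{\KK^d}q_\xi\dd\xi .
\]
Each label is uniformly distributed and independent of its position, so
\begin{equation}\label{eq:qzero}
  q_*=0\qquad\text{when }\chi\ne1 .
\end{equation}
The transform
$\widehat{q_\xi}(\theta)=Q^\chi_{R\theta_1,S\theta_1}(\xi^1)
\prod_{l\ge2}Q^1_{R\theta_l,S\theta_l}(\xi^l)$ is a product of $d$ factors in
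separate variables, each of $L^2$-norm $1$. By \eqref{eq:S}, there is a
measurable choice of $Y_\theta\in\cU(\cK^d)$ such that
$\widehat{q_\xi}(\theta)$ is within $d\eps$ of $Y_\theta(\xi)$ in
$L^2(\KK^d\times\TT^d)$. Since $Y_\theta$ has mean zero, we get
\begin{equation}\label{eq:dec1}
  \widehat{q_\xi}(\theta)=\widehat{q_*}(\theta)+Y_\theta(\xi)+Z_\theta(\xi)
  \qquad\text{with}\quad
  \|\widehat{q_*}\|_2\le d\eps,\quad \|Z\|_2\le d\eps ,
\end{equation}
where $Z_\theta$ has mean zero for each $\theta$.

We also need a second, more accurate expansion. Choose a finite set
$\cK'\supset\cK^d$ of non-zero frequencies of $\KK^d$ such that, for all
$\chi$, the Fourier series in $\xi$ reads
\begin{equation}\label{eq:dec2}
  \widehat{q_\xi}(\theta)=\widehat{q_*}(\theta)
  +\sum_{\kappa\in\cK'}a_\kappa(\theta)\,\e(\kappa\cdot\xi)+Z'_\theta(\xi)
  \qquad\text{with}\quad
  \|Z'\|_2\le\frac{\delta_n}{6m\,|F_{n-1}|^{1/2}} .
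\end{equation}
Again, $Z'_\theta$ has mean zero, and $|a_\kappa|\le M^{d/2}$. We put
$B_n=\max\bigl(B_{n-1},\,|F_{n-1}|^{1/2}\,|\cK'|\,M^{d/2}\bigr)$.

\smallskip\noindent\emph{The return times.}
Let $W$ be given by Lemma~\ref{lem:rokhlin}. Choose
$\eta_{n+1}\le\eta_n/2$ so small that
\begin{equation}\label{eq:sep}
  \text{the sets }\overline W+\iota(s),\ s\in[L]^d,
  \text{ have mutual distances greater than }4\eta_{n+1}.
\end{equation}
As $\eps_{n+1}$ and $\eta_{n+1}$ are now known, we can prepare step $n+1$.
Then choose $h_n\ge h^*_{n+1}$ very large. By Lemma~\ref{lem:gap}, there is a
set $D\subset\{t\in[h_n-L]^d\mid\iota(t)\in W\}$ with
$|D|\,L^d\ge(1-\delta_n/2)\,h_n^d$ to which Proposition~\ref{prop:marks}
applies, for the torus $\KK^d$, the frequencies $\cK'$ and the accuracy
\[
  \delta=\min\bigl(\eps_n/(9m),\ \delta_n/(6mB_n)\bigr).
\]
With the random variables $\xi_t$ from that proposition, we define
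\[
  C_n=\{t+c_i(\xi_t)\mid t\in D,\ i\in[M]^d\},
\]
and give the point $t+c_i(\xi_t)$ the label $\zeta_i(\xi_t)$. The blocks
$t+[L]^d$ with $t\in D$ are disjoint subsets of $F_n$, by the choice of $W$.
Condition \eqref{eq:fill} follows from the size of $D$ and from
$(h_{n-1}/S)^d\ge1-\delta_n/4$. The choices of $R$, $S$ and $W$ give
\begin{equation}\label{eq:drift}
  \|\iota(c)\|\le\eta_n\qquad\text{for all } c\in C_n .
\end{equation}
The function $\rho_n$ from \eqref{eq:rho} is
$|D|^{-1/2}\sum_{t\in D}\delta_t*q_{\xi_t}$. We split it as
\[
  \rho_n=\rho_n^0+\rho_n^1\qquad\text{with}\quad
  \rho_n^0=|D|^{-1/2}\sum_{t\in D}\delta_t*q_* .
\]

\begin{lemma}\label{lem:choice}
The values\/ $\xi_t$ can be chosen such that, for every\/ $\chi$,
\begin{enumerate}
\item $\bigl\||P_n|-1\bigr\|_1\le\eps_n$, and
\item $|F_{n-1}|^{1/2}\,\widehat{\rho_n^1}$ is within\/ $\delta_n$, in\/
  $L^2(\TT^d)$, of a function bounded by\/ $B_n$.
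\end{enumerate}
\end{lemma}

\begin{proof}
For a function $V_\theta(\xi)$, write
$\Sigma V(\theta)=|D|^{-1/2}\sum_{t\in D}\e(\theta\cdot t)\,V_\theta(\xi_t)$.
If each $V_\theta$ has mean zero, pairwise independence gives
$\EE\|\Sigma V\|_2^2=\|V\|_2^2$.

By \eqref{eq:dec1}, we have
$P_n=\widehat{q_*}\cdot\Sigma1+\Sigma Y+\Sigma Z$. Since $\|\Sigma1\|_2=1$,
the first term has $L^1$-norm at most $d\eps$. At each $\theta$, the modulus
of the second term equals $|G_\kappa(\theta)|$ for a non-random
$\kappa\in\cK'$. Therefore,
\[
  \EE\bigl\||P_n|-1\bigr\|_1\le d\eps+\delta+d\eps\le\eps_n/(3m).
\]
By \eqref{eq:dec2}, we have
$\widehat{\rho_n^1}=\sum_{\kappa\in\cK'}a_\kappa G_\kappa+\Sigma Z'$. Put
$b=|F_{n-1}|^{1/2}\sum_\kappa a_\kappa G_\kappa/|G_\kappa|$, where $0/0$ is
read as $1$. Then $|b|\le B_n$, and
\[
  \EE\bigl\||F_{n-1}|^{1/2}\,\widehat{\rho_n^1}-b\bigr\|_2
  \le B_n\delta+\delta_n/(6m)\le\delta_n/(3m).
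\]
By Markov's inequality, all $2m$ required estimates hold simultaneously with
probability at least $1/3$.
\end{proof}

We fix such values, which completes step $n$. The resulting towers define a
system $(\XX,\ZZ^d,\mu)$ as in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:lattice}
Let\/ $\Gamma$ be a countable dense subgroup of\/ $\TT^d$, and let\/
$m\in\NN$. Then the system\/ $(\XX,\ZZ^d,\mu)$ has spectrum of type\/
$(\Gamma,m)$. For\/ $m=1$, it is of rank one.
\end{theorem}

\begin{proof}
By \eqref{eq:drift}, the formula
\[
  \pi(t,a,c_{n+1},c_{n+2},\dots)=\iota(t)+\sum_{k>n}\iota(c_k)
\]
defines an equivariant map $\pi\colon\XX\to\YY$, and the series has norm at
most $2\eta_{n+1}$. By unique ergodicity, $\pi$ maps $\mu$ to Haar measure.
So $\cH_{\mathsf{pp}}=\{\psi\circ\pi\mid\psi\in L^2(\YY)\}$ is a closed
invariant subspace of $\cH_1$ with spectrum of type $(\Gamma,0)$.

Fix $\chi$, and let $\cG_n$ be the set of $\theta$ with
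$|P_k(\theta)|\ge1-\delta_k$ for all $k>n$. By Lemma~\ref{lem:choice}(1) and
\eqref{eq:eps},
\begin{equation}\label{eq:good}
  |\TT^d\setminus\cG_n|\le\sum_{k>n}\frac{\eps_k}{\delta_k}
  \le\frac{\delta_n^2}{B_n^2}.
\end{equation}
On $\cG_n$, all products $|P_{n+1}\cdots P_N|$ are at least $1-\delta_n$.
Lemma~\ref{lem:riesz} thus gives
\begin{equation}\label{eq:lower}
  \sigma_{[g]_n}\;\ge\;(1-\delta_n)^2\,|\widehat g|^2\,1_{\cG_n}\dd\theta
  \qquad\text{for all } g\in\ell^2(F_n).
\end{equation}
Take $g$ to be the unit mass at $0$ and let $n\to\infty$. We see that
Lebesgue measure is absolutely continuous with respect to the maximal
spectral type of $\cH_\chi$. As $\cH_\chi$ has simple spectrum, its
absolutely continuous part is exactly one copy of the regular
representation. It remains to show that the singular subspace of $\cH_\chi$
is contained in $\cH_{\mathsf{pp}}$ for $\chi=1$, and that it is trivial
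otherwise.

Let $\Pi$ be the projection onto the singular subspace. It suffices to
consider $\Pi f$ for unit vectors of the form $f=[g_0]_{n_0}$. For $n>n_0$,
write $f=[g]_{n-1}$, and use the data of step $n$ to split
\[
  f=f_n^0+f_n^1\qquad\text{with}\quad
  f_n^0=[g*\rho_n^0]_n \quad\text{and}\quad f_n^1=[g*\rho_n^1]_n .
\]
The function $g*q_*$ is an average of unit vectors and is supported in the
block. Hence $\|f_n^0\|\le1$ and $\|f_n^1\|\le2$. Let $w$ be the Fourier
transform of $g*\rho_n^1$. Since $|\widehat g|\le|F_{n-1}|^{1/2}$,
Lemma~\ref{lem:choice}(2) shows that $w$ is within $\delta_n$ of a function
bounded by $B_n$. By \eqref{eq:good}, the $L^2$-norm of $w$ on the complement
of $\cG_n$ is at most $2\delta_n$. The measure $\sigma_{f_n^1}$ has total mass
$\|w\|_2^2\le4$, and \eqref{eq:lower} bounds its absolutely continuous part
from below. Therefore,
\[
  \|\Pi f_n^1\|^2\le\|w\|_2^2-(1-\delta_n)^2\int_{\cG_n}|w|^2\dd\theta
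  \le8\delta_n+4\delta_n^2\;\xrightarrow{\ n\to\infty\ }\;0 .
\]
If $\chi\ne1$, then $f_n^0=0$ by \eqref{eq:qzero}, and so $\Pi f=0$.

Let $\chi=1$. Denote by $\XX_n'$ the set of points of $\XX_n$ whose first
coordinate is $t+s$ for some $t\in D$ and $s\in[L]^d$. It contains
$\XX_{n-1}$. The function $f_n^0$ vanishes outside $\XX_n'$, and on $\XX_n'$
it depends only on $s$. Each of its values is an average over $\xi$ of values
of $f$ or of $0$, so $|f_n^0|\le\|f\|_\infty$. For $x\in\XX_n'$, the point
$\pi(x)$ is within $2\eta_{n+1}$ of $W+\iota(s)$. By \eqref{eq:sep}, it
determines $s$. There is thus a Borel function $\psi_n$ on $\YY$, bounded by
$\|f\|_\infty$, with $f_n^0=\psi_n\circ\pi$ on $\XX_n'$. Consequently,
\[
  \|f_n^0-\psi_n\circ\pi\|\le\|f\|_\infty\,
  \mu(\XX\setminus\XX_{n-1})^{1/2}\;\xrightarrow{\ n\to\infty\ }\;0 .
\]
Since $\Pi$ fixes $\psi_n\circ\pi$, we conclude that
$\Pi f=\lim_n\psi_n\circ\pi\in\cH_{\mathsf{pp}}$.
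\end{proof}

\section{Subshifts and Delone dynamical systems}\label{sec:flc}

We now pass to structures of finite local complexity. By Krieger's theorem
\cite{Kri}, an aperiodic ergodic transformation of entropy less than $\log2$
is isomorphic to a strictly ergodic subshift over two letters. By Rosenthal's
theorem \cite{Ros}, a free ergodic $\ZZ^d$-action of finite entropy is
isomorphic to a strictly ergodic subshift over some finite alphabet.

\begin{theorem}\label{thm:main}
Let\/ $G=\ZZ^d$ or\/ $\RR^d$, let\/ $\Gamma$ be a countable dense subgroup
of\/ $\widehat G$, and let\/ $m\in\{0,1,2,\dots,\infty\}$. Then there is a
strictly ergodic\/ $G$-action with spectrum of type\/ $(\Gamma,m)$. It can be
chosen to be
\begin{enumerate}
\item a subshift over a finite alphabet if\/ $G=\ZZ^d$, with two letters
  if\/ $d=1$;
\item the translation action on the hull of an FLC Delone set if\/
  $G=\RR^d$.
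\end{enumerate}
\end{theorem}

\begin{proof}
Let $G=\ZZ^d$. For $m=0$, take the rotation on $\YY$. For $m=\infty$, take
its product with a Bernoulli shift of entropy less than $\log2$. In all other
cases, take the system from Theorem~\ref{thm:lattice}. Its entropy is zero,
because positive entropy implies a Lebesgue component of infinite
multiplicity; see \cite[Sec.~2.3]{KL}. All these actions are free, as they
have $\YY$ as a factor. The theorems just quoted give (1).

Let $G=\RR^d$. The dense group $\Gamma$ contains a basis of $\RR^d$, so we
may assume $\ZZ^d\subset\Gamma$ after a linear change of coordinates. By (1),
there is a strictly ergodic subshift with spectrum of type
$(\Gamma/\ZZ^d,m)$. Its suspension is strictly ergodic, and its unitary
representation is induced from that of the subshift. Induction from $\ZZ^d$
to $\RR^d$ takes a character to the sum of all its extensions, and it takes
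$\ell^2(\ZZ^d)$ to $L^2(\RR^d)$. So the suspension has spectrum of type
$(\Gamma,m)$. Finally, realise the alphabet as a subset of $(0,\frac14)$,
and associate with an element $x$ of the subshift the FLC Delone set
\[
  \ZZ^d\cup\{t+x_t\mathbf u_1\mid t\in\ZZ^d\}.
\]
The lattice and the letters can be recovered from the pairs of points at
distance less than $\frac14$. The hull of this set is therefore topologically
conjugate to the suspension.
\end{proof}

Together with Lemma~\ref{lem:helson}, and with the fact that the eigenvalues
of an ergodic action are simple and form a group, this gives the following
classification.

\begin{coro}\label{coro:class}
Let\/ $U$ be a continuous unitary representation of\/ $G=\ZZ^d$ or\/ $\RR^d$
on a separable Hilbert space. Assume that its eigenvalues are dense in\/
$\widehat G$ and that it has no singular continuous spectrum. Then the
following properties are equivalent.
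\begin{enumerate}
\item $U$ arises from an ergodic probability-preserving action.
\item $U$ arises from a strictly ergodic subshift or FLC Delone dynamical
  system.
\item The eigenvalues of\/ $U$ are simple and form a group, and the
  absolutely continuous part of\/ $U$ is a multiple of the regular
  representation. \qed
\end{enumerate}
\end{coro}

\begin{remark}
By \cite{BLvE}, Theorem~\ref{thm:main} translates into a statement on
diffraction. For the subshifts and Delone sets above, the diffraction measure
of each locally derived factor consists of Bragg peaks in $\Gamma$ and an
absolutely continuous part, and every point of $\Gamma$ carries a Bragg peak
of some such factor. For $G=\ZZ$ and $m=1$, the whole spectrum is simple. A
continuous function of maximal spectral type, which exists by \cite{Fra}, is
then a cyclic vector. The diffraction measure of one weighted Dirac comb thus
determines the unitary representation, including its multiplicity, although
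the spectrum is mixed.
\end{remark}

\begin{remark}
Density of $\Gamma$ entered twice, in Lemma~\ref{lem:helson} and in the
freeness of the rotation that is needed for Lemma~\ref{lem:rokhlin}. We have
not treated non-dense groups of eigenvalues, nor spectra with a singular
continuous part. Our towers also grow very fast, and the construction does
not say which pairs $(\Gamma,m)$ occur for substitution systems.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Ag} O.N.~Ageev, Dynamical systems with an even-multiplicity Lebesgue
component in the spectrum, \emph{Math.\ USSR Sb.} \textbf{64} (1989)
305--317.

\bibitem{AS} N.~Alon and J.H.~Spencer, \emph{The Probabilistic Method}, 3rd
ed., Wiley, Hoboken (2008).

\bibitem{BLvE} M.~Baake, D.~Lenz and A.~van Enter, Dynamical versus
diffraction spectrum for structures with finite local complexity,
\emph{Ergodic Th.\ \& Dynam.\ Syst.} \textbf{35} (2015) 2017--2043;
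arXiv:1307.7518.

\bibitem{Bou} J.~Bourgain, On the spectral type of Ornstein's class one
transformations, \emph{Israel J.\ Math.} \textbf{84} (1993) 53--63.

\bibitem{Con} J.-P.~Conze, Entropie d'un groupe ab\'elien de
transformations, \emph{Z.\ Wahrsch.\ Verw.\ Geb.} \textbf{25} (1972) 11--30.

\bibitem{Dan2} A.I.~Danilenko, Funny rank-one weak mixing for nonsingular
Abelian actions, \emph{Israel J.\ Math.} \textbf{121} (2001) 29--54.

\bibitem{Dan} A.I.~Danilenko, A survey on spectral multiplicities of ergodic
actions, \emph{Ergodic Th.\ \& Dynam.\ Syst.} \textbf{33} (2013) 81--117;
arXiv:1104.1961.

\bibitem{Fra} K.~Fr\k{a}czek, On a function that realizes the maximal
spectral type, \emph{Studia Math.} \textbf{124} (1997) 1--7.

\bibitem{Frank} N.P.~Frank, Substitution sequences in $\ZZ^d$ with a
non-simple Lebesgue component in the spectrum, \emph{Ergodic Th.\ \& Dynam.\
Syst.} \textbf{23} (2003) 519--532.

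\bibitem{Gue} M.~Guenais, Morse cocycles and simple Lebesgue spectrum,
\emph{Ergodic Th.\ \& Dynam.\ Syst.} \textbf{19} (1999) 437--446.

\bibitem{HvN} P.R.~Halmos and J.~von Neumann, Operator methods in classical
mechanics II, \emph{Ann.\ Math.} \textbf{43} (1942) 332--350.

\bibitem{Hel} H.~Helson, Cocycles on the circle, \emph{J.\ Operator Theory}
\textbf{16} (1986) 189--199.

\bibitem{HP} H.~Helson and W.~Parry, Cocycles and spectra, \emph{Ark.\ Mat.}
\textbf{16} (1978) 195--206.

\bibitem{KL} A.~Kanigowski and M.~Lema\'nczyk, Spectral theory of dynamical
systems, arXiv:2006.11616.

\bibitem{Kri} W.~Krieger, On unique ergodicity, in \emph{Proc.\ Sixth
Berkeley Symp.\ Math.\ Statist.\ Probab.}, vol.~II, Univ.\ California Press,
Berkeley (1972), pp.~327--346.

\bibitem{Lem} M.~Lema\'nczyk, Toeplitz $\ZZ_2$-extensions, \emph{Ann.\ Inst.\
H.~Poincar\'e Probab.\ Statist.} \textbf{24} (1988) 1--43.

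\bibitem{LLL} A.K.~Lenstra, H.W.~Lenstra and L.~Lov\'asz, Factoring
polynomials with rational coefficients, \emph{Math.\ Ann.} \textbf{261}
(1982) 515--534.

\bibitem{Lit} J.E.~Littlewood, On the mean values of certain trigonometrical
polynomials, \emph{J.\ London Math.\ Soc.} \textbf{36} (1961) 307--334.

\bibitem{MN} J.~Mathew and M.G.~Nadkarni, A measure preserving transformation
whose spectrum has Lebesgue component of multiplicity two, \emph{Bull.\
London Math.\ Soc.} \textbf{16} (1984) 402--406.

\bibitem{OAI1} OpenAI, A smooth three-torus diffeomorphism with simple
Lebesgue spectrum, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{OAI2} OpenAI, Asymptotically minimal maxima of real Littlewood
polynomials, and Ultraflat real Littlewood polynomials, preprints (2026).

\bibitem{Orn} D.S.~Ornstein, On the root problem in ergodic theory, in
\emph{Proc.\ Sixth Berkeley Symp.\ Math.\ Statist.\ Probab.}, vol.~II, Univ.\
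California Press, Berkeley (1972), pp.~347--356.

\bibitem{Que} M.~Queff\'elec, \emph{Substitution Dynamical Systems --
Spectral Analysis}, 2nd ed., LNM 1294, Springer, Berlin (2010).

\bibitem{Ros} A.~Rosenthal, Finite uniform generators for ergodic, finite
entropy, free actions of amenable groups, \emph{Probab.\ Th.\ Rel.\ Fields}
\textbf{77} (1988) 147--166.

\bibitem{Zyg} A.~Zygmund, \emph{Trigonometric Series}, vol.~I, 2nd ed.,
Cambridge Univ.\ Press, Cambridge (1959).

\end{thebibliography}

\end{document}
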